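# Analytic capacity and Menger curvature in the dilute limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tolsa's solution of Painlevé's problem compares analytic capacity with a capacity defined by Menger curvature, up to constant factors. We first prove that this comparison is asymptotically an identity. If a compact plane set has analytic capacity at most $\varepsilon r$ in every disk of radius $r$, then the two capacities, suitably normalized, agree up to a factor $1+O(\varepsilon^\alpha)$. No regularity or separation is assumed. Secondly, we determine the deficit in the subadditivity inequality for any number of weakly interacting compact sets: to leading order it is one sixth of a curvature. Finally, we find the exact asymptotics of analytic capacity for the approximations of the four-corner Cantor set and of other one-dimensional self-similar sets.

**Keywords.** Analytic capacity, Menger curvature, Garabedian function, subadditivity, Cantor set.

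**2020 Mathematics Subject Classification.** Primary 30C85. Secondary 30E20, 28A75, 28A80.

## 1. Introduction

### 1.1. From subadditivity to curvature

Let $E\subset\mathbb C$ be compact, and let $\Omega_E$ be the component of $\widehat{\mathbb C}\setminus E$ that contains $\infty$. The analytic capacity of Ahlfors [1] is
$$\gamma(E)=\sup\{|f'(\infty)|: f\in H^\infty(\Omega_E),\ \|f\|_\infty\le1,\ f(\infty)=0\}.$$
Zhong [18] recently answered a question of Smith by showing that a disk of radius $r$ raises $\gamma$ by at most $r$. The same paper computes the first-order effect of adjoining a small compact set of any shape. Sarkar [12] then proved that
$$\gamma(E\cup F)\le\gamma(E)+\gamma(F)\tag{SA}$$
for all compact $E,F$.

These inequalities are exact, but the geometric description of $\gamma$ itself is known only up to constant factors. Let $c(x,y,z)$ be the reciprocal of the radius of the circle through $x,y,z$, with $c=0$ for collinear or coincident points. For a finite positive measure $\mu$, put
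$$c_\mu^2(x)=\iint c(x,y,z)^2\,d\mu(y)\,d\mu(z),\qquad c^2(\mu)=\int c_\mu^2\,d\mu .$$
Let $\mathcal M(E)$ be the set of positive measures on $E$ with $\mu(D(x,r))\le r$ for all open disks. Define the *curvature capacity*
$$\mathfrak c(E)=\sup\{\|\mu\|:\ \mu\in\mathcal M(E),\ c^2(\mu)\le3\|\mu\|\}.\tag{1.1}$$
Melnikov [9] proved the first of the inequalities
$$C^{-1}\mathfrak c(E)\le\gamma(E)\le C\,\mathfrak c(E),\tag{T}$$
and Tolsa [14] proved the second, which solved Painlevé's problem. For (T), the number $3$ in (1.1) could be replaced by any positive constant.

**Question 1.1.** Does curvature determine the value of analytic capacity, or only its order of magnitude?

A segment of length $L$ has $\gamma=L/4$ and $\mathfrak c=L/2$. Here the curvature vanishes and only the growth condition matters. Curvature becomes the active constraint for sets that are nearly removable at every scale. We call $E$ **$\varepsilon$-dilute** if
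$$\gamma(E\cap\overline D(x,r))\le\varepsilon r\qquad\text{for all }x\in\mathbb C,\ r>0 .$$
Our first result answers Question 1.1 for all such sets.

**Theorem A.** *There are absolute constants $C,\alpha>0$ such that every $\varepsilon$-dilute compact set $E$ satisfies*
$$|\gamma(E)-\mathfrak c(E)|\le C\varepsilon^\alpha\,\gamma(E).$$

Thus, in the dilute limit, an extremal problem for bounded holomorphic functions has the same value as an extremal problem involving only positive measures and circumradii. The normalization $3$ in (1.1) is essential for this.

The proof starts from (T) and improves it. Let $\omega$ be an extreme value of $\gamma/\mathfrak c$ over all $\varepsilon$-dilute sets. We cut $E$ into pieces at the scales where the extremal measure for $\mathfrak c$ has accumulated a small fraction $\delta$ of its curvature. Passing to the pieces raises $\mathfrak c$ by the factor $1+\delta/2$. Reassembling them lowers $\gamma$ by a term that is cubic in their capacities. The two effects balance only if $\omega=\omega^3$.

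### 1.2. From the deficit in subadditivity to Cantor sets

The cubic term is the deficit in (SA). To state it, let $F_1,\dots,F_n$ be compact sets with connected complements. Suppose that $F_j\subset\overline D(x_j,r_j)$ and, for some $0<s\le1$,
$$\operatorname{dist}(F_i\cup\{x_i\},F_j\cup\{x_j\})\ge s(r_i+r_j)\qquad(i\ne j).\tag{1.2}$$
Write
$$\rho_j=\gamma(F_j),\quad \rho=\sum_j\rho_j\delta_{x_j},\quad S=\sum_j\rho_j,\quad D_j=\frac{\rho_j}{r_j}+\sum_{i\ne j}\frac{\rho_i(r_i+r_j)}{|x_i-x_j|^2}.$$

**Theorem B.** *There are absolute constants $C,\delta_0>0$ with the following property. Let $0<\delta\le\delta_0$. Suppose that $D_j\le s\delta^2$ for all $j$ and that*
$$\int_Ac_\rho^2\,d\rho\le\delta\rho(A)+\delta^2S\qquad\text{for every }A\subset\{x_1,\dots,x_n\}.\tag{1.3}$$
*Then*
$$\Big|\sum_j\gamma(F_j)-\gamma\Big(\bigcup_jF_j\Big)-\frac16c^2(\rho)\Big|\le C\delta^{9/8}S .$$

For a fixed number of small disks, second-order expansions go back to Melnikov [9] and to Younsi and Ransford [17, Theorem 7.3]. In Theorem B the shapes are arbitrary, the sizes may differ, and the error does not depend on $n$. Our trial functions extend to many sets those used for two sets in [18, Proposition 6.2].

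The standard test case is the four-corner Cantor set, which has positive length and zero analytic capacity [5]. Mateu, Tolsa and Verdera [7] proved that its $n$th approximation has capacity comparable to $n^{-1/2}$, confirming a conjecture of Eiderman [3]. The same order of magnitude is obtained for a class of self-similar sets in [6, Theorem 6.1]. We are not aware of an earlier proof that the normalized capacities converge.

Let $f_1,\dots,f_N$ be similarities of ratio $1/N$, where $N\ge2$. Assume that their attractor $K$ has pairwise disjoint pieces $f_i(K)$. Let $\nu$ be the self-similar probability measure on $K$ with equal weights. Let $\Lambda$ be the integral of $c^2$ with respect to $\nu\times\nu\times\nu$ over the triples that do not lie in a single piece $f_i(K)$.

**Theorem C.** *We have $0<\Lambda<\infty$, and the following hold.*

(i) *Let $F$ be any compact set with $\gamma(F)>0$, and put $K_n=\bigcup f_{i_1}\circ\dots\circ f_{i_n}(F)$. Then*
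$$\lim_{n\to\infty}\sqrt n\,\gamma(K_n)=\sqrt{3/\Lambda}.$$

(ii) *Let $K(\lambda)$ be the four-corner Cantor set of ratio $\lambda$ in the unit square, and let $\Lambda$ be the constant of $K(1/4)$. Then*
$$\lim_{\lambda\downarrow1/4}\frac{\gamma(K(\lambda))}{\sqrt{4\lambda-1}}=\sqrt{6/\Lambda}.$$

The limit in (i) does not depend on $F$. We do not evaluate $\Lambda$ in closed form. Nor do we determine the best constants in (T) for sets that are not dilute.

Section 2 collects the facts we use about curvature and the Garabedian extremizers. Section 3 proves Theorem B. Section 4 constructs the decomposition of a dilute set and proves Theorem A. Section 5 treats Cantor sets.

## 2. Capacity, curvature, and duality

### 2.1. Definitions and conventions

Until Section 5, all implied constants are absolute. We use freely that $\gamma$ is monotone, scales linearly under similarities, and is continuous along decreasing sequences of compact sets [15]. Filling the bounded complementary components of a set changes neither its capacity nor that of its union with another set.

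The two deep results that we quote are (T) and (SA), the latter being [12, Theorem 1.4]. One consequence of (SA) is used below. Suppose that $A\subset B$ are compact and $\gamma(A)\le a\le\gamma(B)$. Then there are compact sets between $A$ and $B$ whose capacities are arbitrarily close to $a$. To see this, cut $B$ into pieces of small diameter and adjoin them to $A$ one at a time.

We write $c^2(\mu_1,\mu_2,\mu_3)$ for the integral of $c^2$ against $\mu_1\times\mu_2\times\mu_3$. If $L_{yz}$ is the line through $y$ and $z$, then
$$c(x,y,z)=\frac{2\operatorname{dist}(x,L_{yz})}{|x-y||x-z|}\le\frac2{|x-y|}.\tag{2.1}$$
Suppose that $|x'-y|/|x-y|$ and $|x'-z|/|x-z|$ lie in $[1/M,M]$. Since $\operatorname{dist}(x,L_{yz})\le\min(|x-y|,|x-z|)$, formula (2.1) gives
$$|c(x,y,z)-c(x',y,z)|\lesssim M^C\frac{|x-x'|}{|x-y||x-z|}.\tag{2.2}$$
Melnikov's identity [9, 10] states that, for distinct points,
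$$c(z_1,z_2,z_3)^2=\sum_{\sigma\in S_3}\frac1{(z_{\sigma_1}-z_{\sigma_2})\overline{(z_{\sigma_1}-z_{\sigma_3})}}.\tag{2.3}$$

**Lemma 2.1.** *Let $x_j\in A_j\subset\overline D(x_j,r_j)$ and $\operatorname{dist}(A_i,A_j)\ge s(r_i+r_j)$ for $i\ne j$. Let $\nu$ be a positive measure on $\bigcup A_j$, and put $m_j=\nu(A_j)$. Assume that*
$$m_j\le\theta r_j,\qquad \sum_{i\ne j}\frac{m_i}{|x_i-x_j|^2}\le\frac\theta{r_j}\qquad\text{for all }j.$$
*Then the triples with exactly two points in the same $A_j$ contribute at most $Cs^{-2}\theta^2\|\nu\|$ to $c^2(\nu)$. Moreover,*
$$\sum_{i,j,k\ \mathrm{distinct}}\int_{A_i\times A_j\times A_k}|c(x,y,z)-c(x_i,x_j,x_k)|^2\,d\nu^3\lesssim s^{-C}\theta^2\|\nu\|.$$

*Proof.* Distances between points of $A_i$ and $A_j$ agree with $|x_i-x_j|$ up to a factor $2/s$. By (2.1), the first contribution is at most
$$Cs^{-2}\sum_jm_j^2\sum_{i\ne j}m_i|x_i-x_j|^{-2}.$$
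For the second estimate, move the three points to their centers one at a time. By (2.2), each move contributes at most
$$Cs^{-C}\sum_jm_j\Big(r_j\sum_{i\ne j}m_i|x_i-x_j|^{-2}\Big)^2.$$
The hypotheses bound both expressions as claimed. ∎

### 2.2. The Garabedian extremizers

Let $F$ be a compact set with connected complement, bounded by finitely many disjoint analytic Jordan curves. Write $I_F(g)=(2\pi)^{-1}\int_{\partial F}|g|^2\,|d\zeta|$. For functions holomorphic on a neighborhood of $\overline{\Omega_F}$, Garabedian's duality gives
$$\gamma(F)=\min_{g(\infty)=1}I_F(g)=\max_{g(\infty)=0}\big(2\operatorname{Re}g'(\infty)-I_F(g)\big).\tag{2.4}$$
See [4], [17, Section 3] and [18, Lemma 2.1]. The minimizer $q$ and the maximizer $h$ satisfy
$$q=1+O(z^{-2}),\qquad h'(\infty)=\gamma(F),\qquad h\,d\zeta=i\bar q\,|d\zeta|\ \text{ on }\partial F,$$
where $\partial F$ is oriented counterclockwise. In particular $I_F(q)=I_F(h)=\gamma(F)$, and $q,h$ are orthogonal on $\partial F$.

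Cauchy's formula gives, for $w\in\Omega_F$,
$$q(w)h(w)=\frac1{2\pi}\int_{\partial F}\frac{|q|^2\,|d\zeta|}{w-\zeta},\qquad q(w)^2-1=\frac1{2\pi i}\int_{\partial F}\frac{q^2\,d\zeta}{w-\zeta}.\tag{2.5}$$
The first of these two measures is positive and has mass $\gamma(F)$. The second has total variation $\gamma(F)$ and integral zero.

## 3. The deficit in subadditivity

We use the notation of Theorem B and put $F=\bigcup F_j$. For vectors $\varphi,\psi\in\mathbb C^n$ define
$$(T\varphi)_j=\sum_{i\ne j}\frac{\varphi_i\rho_i}{x_j-x_i},\qquad\langle\varphi,\psi\rangle=\sum_j\rho_j\varphi_j\overline{\psi_j},\qquad\|\varphi\|^2=\langle\varphi,\varphi\rangle .$$

### 3.1. Two trial functions

**Lemma 3.1.** *Suppose that $D_j\le s\delta^2$ for all $j$ and that $\delta$ is small. Then*
$$\gamma(F)\ge S-\|T1\|^2-C\delta^2(S+\|T1\|^2).\tag{3.1}$$
*If $|b_j|\le1$ for all $j$, then also*
$$\gamma(F)\le S+\|b\|^2-2\operatorname{Re}\sum_j\rho_jb_j(T1)_j+C(\|Tb\|^2+\delta^2S).\tag{3.2}$$

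*Proof.* Approximate each $F_j$ from outside by filled sets with analytic boundary. The hypotheses persist up to absolute factors, and the two inequalities pass to the limit. We may therefore assume that $F_j$ has extremizers $q_j,h_j$.

Let $w\in\partial F_j$, $i\ne j$ and $\zeta\in\partial F_i$. By (1.2),
$$\Big|\frac1{w-\zeta}-\frac1{x_j-x_i}\Big|\lesssim\frac{r_i+r_j}{s|x_i-x_j|^2}.$$
Put $e_{ij}=\rho_i(r_i+r_j)/(s|x_i-x_j|^2)$, so that $\sum_{i\ne j}e_{ij}\lesssim\delta^2$. From (2.5),
$$q_i(w)^2=1+O(e_{ij}),\qquad q_i(w)h_i(w)=\frac{\rho_i}{x_j-x_i}+O(e_{ij}).$$
Also $\rho_i/|x_i-x_j|\lesssim D_i/s\lesssim\delta^2$. Let $Q_j=\prod_{i\ne j}q_i$. On $\partial F_j$, for any $b$ with $|b_i|\le1$, we obtain
$$|Q_j|^2=1+O(\delta^2),\qquad\sum_{i\ne j}b_i\frac{h_i}{q_i}=(Tb)_j+O(\delta^2).\tag{3.3}$$

Take the trial functions
$$H=\sum_jh_jQ_j,\qquad G=\prod_jq_j+\sum_jb_jh_jQ_j .$$
They satisfy $H(\infty)=0$, $H'(\infty)=S$ and $G(\infty)=1$. By (3.3), on $\partial F_j$,
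$$H=Q_j\big(h_j+((T1)_j+O(\delta^2))q_j\big),\qquad G=Q_j\big((1+(Tb)_j+O(\delta^2))q_j+b_jh_j\big).$$
The functions $q_j,h_j$ are orthogonal there, and both have energy $\rho_j$. Hence
$$I_F(H)=(1+O(\delta^2))(S+\|T1\|^2),$$
$$I_F(G)=\sum_j\rho_j\big(|1+(Tb)_j|^2+|b_j|^2\big)+O\big(\delta^2(S+\|Tb\|^2)\big).$$
Antisymmetry of the kernel gives $\sum_j\rho_j(Tb)_j=-\sum_j\rho_jb_j(T1)_j$. Both inequalities now follow from (2.4). ∎

### 3.2. Truncation of the Cauchy sums

The natural choice in (3.2) is $b=\overline{T1}$. We truncate this vector in order to control $Tb$. The argument uses the polarized form of (2.3), as in Verdera's proof of the $T(1)$ theorem [16].

**Lemma 3.2.** *Under the hypotheses of Theorem B,*
$$\|T1\|^2=\tfrac16c^2(\rho)+O(\delta^4S)\lesssim\delta S.$$
*Let $\chi$ be the indicator of $\{j:|(T1)_j|>\delta^{1/4}\}$, and put $b=(1-\chi)\overline{T1}$. Then*
$$\|\chi T1\|^2\lesssim\delta^{9/8}S,\qquad\|Tb\|^2\lesssim\delta^{3/2}S.$$

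*Proof.* We have
$$\sum_{i\ne j}\frac{\rho_i^2\rho_j}{|x_i-x_j|^2}\le\sum_i\rho_iD_i^2\le\delta^4S.$$
Summing (2.3) over distinct triples therefore gives, for $0\le\varphi,\psi,\eta\le1$,
$$c^2(\varphi\rho,\psi\rho,\eta\rho)=2\operatorname{Re}\big(\langle\varphi T\psi,T\eta\rangle+\langle\psi T\varphi,T\eta\rangle+\langle\eta T\varphi,T\psi\rangle\big)+O(\delta^4S).\tag{3.4}$$
The weights $(1,1,1)$, together with (1.3), give the first assertion.

The weights $(\varphi,\varphi,1)$ give $\|T\varphi\|^2\lesssim\delta S+\|T1\|\|T\varphi\|$. Hence $\|T\varphi\|^2\lesssim\delta S$. Splitting a complex vector into four nonnegative ones, we get
$$\|Tb\|^2\lesssim\max_j|b_j|^2\,\delta S\le\delta^{3/2}S.$$

By Chebyshev's inequality, $\|\chi\|^2\lesssim\delta^{1/2}S$. Thus (1.3) yields $c^2(\chi\rho,\rho,\rho)\lesssim\delta^{3/2}S$. Apply (3.4) in turn with the weights $(\chi,\chi,\chi)$, $(\chi,\chi,1)$ and $(\chi,1,1)$:
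$$\begin{aligned}
\|\chi T\chi\|^2&\lesssim\delta^{3/2}S,\\
\|T\chi\|^2&\lesssim\delta^{3/2}S+\|T1\|\,\|\chi T\chi\|\lesssim\delta^{5/4}S,\\
\|\chi T1\|^2&\lesssim\delta^{3/2}S+\|T1\|\,\|T\chi\|\lesssim\delta^{9/8}S.
\end{aligned}$$
This proves the lemma. ∎

*Proof of Theorem B.* Inequality (3.1) and Lemma 3.2 give $\gamma(F)\ge S-\frac16c^2(\rho)-C\delta^2S$. With the vector $b$ of Lemma 3.2, inequality (3.2) gives
$$\gamma(F)\le S-\|T1\|^2+\|\chi T1\|^2+C\delta^{3/2}S\le S-\tfrac16c^2(\rho)+C\delta^{9/8}S.\qquad∎$$

## 4. Comparison of the two capacities

By (T), it suffices to prove Theorem A for small $\varepsilon$ and for $\mathfrak c(E)>0$. Put
$$\delta=\varepsilon^{1/A},\qquad s=\delta^4 .$$
Finitely many errors of size $\varepsilon^{1/2}s^{-C}$ will occur, each with an absolute exponent $C$. We fix the absolute constant $A$ so large that all of them are $O(\delta^2)$ and that $\varepsilon^{1/2}\le s\delta^3$.

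Throughout this section $E$ is $\varepsilon$-dilute. Every compact subset of $E$ is then $\varepsilon$-dilute as well.

### 4.1. The extremal measure

The following variational argument is of the kind introduced by Tolsa [13]. In our setting the growth constraint turns out to be inactive.

**Lemma 4.1.** *The functional $J(\mu)=\|\mu\|-\frac19c^2(\mu)$ has a maximizer $\mu$ on $\mathcal M(E)$. It satisfies*
$$\|\mu\|=\mathfrak c(E),\qquad\mu(D(x,r))\lesssim\varepsilon r,\qquad c_\mu^2=3\quad\mu\text{-a.e.}$$

*Proof.* The set $\mathcal M(E)$ is weak-$*$ compact and the kernel $c^2$ is lower semicontinuous. So a maximizer exists, and it has finite curvature.

For a Borel set $B$, the derivative of $J((1+t1_B)\mu)$ at $t=0$ is $\int_B(1-\frac13c_\mu^2)\,d\mu$. Small negative $t$ are allowed, so $c_\mu^2\le3$ almost everywhere. The restriction of $\mu$ to any disk is therefore admissible in (1.1). By (T),
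$$\mu(D(x,r))\le\mathfrak c(E\cap\overline D(x,r))\lesssim\varepsilon r.$$
Consequently small positive $t$ are allowed too, and $c_\mu^2=3$ almost everywhere.

It follows that $J(\mu)=\frac23\|\mu\|$. Every $\sigma$ admissible in (1.1) has $J(\sigma)\ge\frac23\|\sigma\|$. Hence $\|\mu\|=\mathfrak c(E)$. ∎

Fix this measure $\mu$. Its growth bound gives
$$\int_{|y-x|>r}\frac{d\mu(y)}{|y-x|^2}\lesssim\frac\varepsilon r.\tag{4.1}$$

### 4.2. The stopping scale

Define the truncated potential
$$p_r(x)=\iint_{|y-x|>r,\ |z-x|>r}c(x,y,z)^2\,d\mu(y)\,d\mu(z).$$
It increases to $c_\mu^2(x)$ as $r\downarrow0$. It varies slowly, in the sense that
$$0\le p_{r/2}(x)-p_r(x)\lesssim\varepsilon^2,\qquad\big|p_r(x)^{1/2}-p_r(x')^{1/2}\big|\lesssim\varepsilon\quad\text{if }|x-x'|\le r.\tag{4.2}$$
The first estimate follows from (2.1), (4.1) and the growth bound. For the second, use (2.2), (4.1) and Minkowski's inequality on the region $|y-x|,|z-x|>2r$. The first estimate accounts for the change in the region of integration.

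Following the regularization of David and Semmes [2], put
$$d_0(y)=\inf\{r>0:p_r(y)\le3\delta\},\qquad d(x)=\inf_{y\in E}\big(d_0(y)+|x-y|\big).$$
The function $d$ is $1$-Lipschitz on $\mathbb C$.

**Lemma 4.2.** *Let $x\in E$ and $r>0$.*

(i) *If $r<d(x)$, then $p_r(x)>3\delta$.*

(ii) *If $r\ge s\,d(x)/100$, then $p_r(x)\le3\delta+O(\delta^2)$.*

*Moreover, $\mu(\{d=0\})=0$.*

*Proof.* Part (i) holds because $d\le d_0$ on $E$.

For (ii), let $R=\max(r,d(x))$. There is $y\in E$ with $d_0(y)+|x-y|<2R$, and so $p_{2R}(y)\le3\delta$. By (4.2), moving from $y$ to $x$ and halving the radius $O(\log(1/s))$ times changes this bound by $O(\delta^2)$.

If $x\in E$ and $d(x)=0$, then (ii) gives $c_\mu^2(x)<3$. Such points form a $\mu$-null set by Lemma 4.1. ∎

Given a translate of the dyadic grid, consider the maximal half-open squares $Q$ on which $d\ge10\ell(Q)$, where $\ell(Q)$ is the side length. We call them *Whitney squares*. They partition $\{d>0\}$, and
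$$10\ell(Q)\le d\le23\ell(Q)\quad\text{on }Q.$$
Let $Q^\circ$ be the closed concentric square of side $(1-2s)\ell(Q)$, and put $E_Q=E\cap Q^\circ$.

We choose the grid by averaging, as in [11]. Let $\Gamma$ be the set of points lying within $3s\ell(Q)$ of $\partial Q$ for some Whitney square $Q$. For such a point $x$ we have $d(x)/24\le\ell(Q)\le d(x)/9$. This leaves at most two possible side lengths, and they do not depend on the translate. A fixed point of $E$ therefore belongs to $\Gamma$ with probability $O(s)$ under a random translation. Fix a grid for which
$$\mu(\Gamma)\lesssim s\|\mu\|.\tag{4.3}$$

### 4.3. The capacities of the pieces

**Lemma 4.3.** (i) *If $x\in E$, $r>0$ and $r\ge s\,d(x)/25$, then*
$$\gamma(E\cap\overline D(x,r))\lesssim\mu(D(x,2r)).$$

(ii) *For every Whitney square $Q$,*
$$(1-\delta)^{-1/2}\mu(Q^\circ)\le\mathfrak c(E_Q)\le\big((1-\delta)^{-1/2}+O(\delta^2)\big)\mu(Q).$$

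*Proof.* We treat the two upper bounds together. In case (i) take $U=D(x,2r)$, $B=E\cap\overline D(x,r)$ and $g=r$. In case (ii) take $U=Q$, $B=E_Q$ and $g=s\ell(Q)$. In both cases
$$\operatorname{dist}(B,\mathbb C\setminus U)\ge g,\qquad\operatorname{diam}B\lesssim g/s.$$
By Lemma 4.2(ii), $p_{g/2}\le3\delta+O(\delta^2)$ on $B$.

Let $\mu'$ be the restriction of $\mu$ to $\mathbb C\setminus U$. For a positive measure $\sigma$ we have
$$J(\mu'+\sigma)-J(\mu')=\|\sigma\|-\tfrac19c^2(\sigma)-\tfrac13c^2(\sigma,\sigma,\mu')-\tfrac13c^2(\sigma,\mu',\mu').\tag{4.4}$$
Let $\sigma_B$ be the measure given by Lemma 4.1 for the set $B$, and take $\sigma=(1-\delta)^{1/2}\sigma_B$. Both $\mu'$ and $\sigma$ have growth $O(\varepsilon)$, so $\mu'+\sigma\in\mathcal M(E)$. By (2.1) and (4.1),
$$c^2(\sigma,\sigma,\mu')\lesssim\frac{\varepsilon\|\sigma\|^2}{g}\lesssim\frac{\varepsilon^2\|\sigma\|}{s},\qquad c^2(\sigma,\mu',\mu')\le(3\delta+O(\delta^2))\|\sigma\|.$$
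Also $c^2(\sigma)=3(1-\delta)\|\sigma\|$. Since $\mu$ maximizes $J$, formula (4.4) gives
$$\big(\tfrac23(1-\delta)^{3/2}-O(\delta^2)\big)\mathfrak c(B)\le J(\mu)-J(\mu').\tag{4.5}$$
The right side is at most $\mu(U)$. Together with (T), this proves (i).

In case (ii), let $\mu''=\mu|_Q$. Integrating $c_\mu^2=3$ over $Q$ gives
$$c^2(\mu'')+2c^2(\mu'',\mu'',\mu')+c^2(\mu'',\mu',\mu')=3\mu(Q).$$
By Lemma 4.2(i), $c^2_{\mu'}\ge p_{2\ell(Q)}>3\delta$ on $E\cap Q$. Using (4.4) with $\sigma=\mu''$, we find
$$J(\mu)-J(\mu')\le\mu(Q)-\tfrac19\big(3\mu(Q)+2c^2(\mu'',\mu',\mu')\big)\le\tfrac23(1-\delta)\mu(Q).$$
With (4.5), this gives the upper bound in (ii).

Finally, the curvature potential of $\mu|_{Q^\circ}$ is at most $3-p_{2\ell(Q)}\le3(1-\delta)$ almost everywhere on $Q^\circ$. Thus $(1-\delta)^{-1/2}\mu|_{Q^\circ}$ is admissible in (1.1) for $E_Q$. This is the lower bound. ∎

### 4.4. A separated family

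For Whitney squares $Q_j$, write $x_j$ for the center, $\ell_j$ for the side length, and $m_j=\mu(Q_j^\circ)$. The inner squares satisfy $\operatorname{dist}(Q_i^\circ,Q_j^\circ)\ge s(\ell_i+\ell_j)$. The growth bound and (4.1) give
$$m_j\lesssim\varepsilon\ell_j,\qquad\sum_{i\ne j}\frac{m_i}{|x_i-x_j|^2}\lesssim\frac\varepsilon{\ell_j}.\tag{4.6}$$

**Lemma 4.4.** *There is a finite family of Whitney squares $Q_j$ with $m_j>0$ such that:*

(i) $\mu(Q_j)\le(1+2\delta^2)m_j$ *for every $j$;*

(ii) $m_j/\ell_j+\sum_{i\ne j}m_i(\ell_i+\ell_j)|x_i-x_j|^{-2}\le\varepsilon^{1/2}$ *for every $j$;*

(iii) $\sum_jm_j\ge(1-C\delta^2)\|\mu\|$ *and* $\gamma(E)\le\gamma(\bigcup_jE_{Q_j})+C\delta^2\|\mu\|$;

(iv) *the measure $m=\sum_jm_j\delta_{x_j}$ satisfies*
$$c^2(m)=(3\delta+O(\delta^2))\|\mu\|,\qquad\int_Bc_m^2\,dm\lesssim\delta\,m(B)+\delta^2\|\mu\|\quad\text{for all }B.$$

*Proof.* By Lemma 4.2 we can choose $t>0$ with $\mu(\{d\le100t\})\le\delta^2\|\mu\|$. Start with the finitely many Whitney squares that meet $E$ and have side at least $t$.

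First discard the squares with $\mu(Q)=0$ or $\mu(Q\setminus Q^\circ)>\delta^2\mu(Q)$. By (4.3), their total $\mu$-measure is $O(\delta^2\|\mu\|)$. The remaining squares satisfy (i).

By (4.6) and symmetry in $i,j$, the left side of (ii), summed with the weights $m_j$, is $O(\varepsilon\|\mu\|)$. Discard the squares for which (ii) fails. Their total measure is $O(\varepsilon^{1/2}\|\mu\|)$, and (ii) holds for the surviving family. The first assertion of (iii) follows.

The part of $E$ outside $\bigcup E_{Q_j}$ is covered by compact sets of three kinds.

- The sets $E_Q$ of the discarded squares. By Lemma 4.3(ii) and (T), their capacities add up to $O(\delta^2\|\mu\|)$.
- Sets covering $E\cap(Q\setminus Q^\circ)$, where $\ell(Q)\ge t$. Cover this set by closed disks of radius $s\ell(Q)$ centered on it, with bounded overlap of the doubled disks. These doubles lie in $\Gamma$. Their overlap remains bounded as $Q$ varies, because nearby Whitney squares have comparable size. By Lemma 4.3(i) and (4.3), the capacities of the parts of $E$ in these disks add up to $O(s\|\mu\|)$.
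- Sets covering $E\cap\{d\le23t\}$. Cover it in the same way by disks of radius $t$. By Lemma 4.3(i), the capacities add up to $O(\mu(\{d\le100t\}))$.

The second assertion of (iii) now follows from (SA).

For (iv), let $\nu$ be the restriction of $\mu$ to $\bigcup Q_j^\circ$. Let $\mathcal T$ be the set of triples whose points lie in three different inner squares. For $x\in E_{Q_j}$, Lemma 4.2(ii) gives
$$\iint_{(x,y,z)\in\mathcal T}c^2\,d\nu(y)\,d\nu(z)\le p_{s\ell_j/2}(x)\le3\delta+O(\delta^2).\tag{4.7}$$

In the other direction, $p_{2\ell_j}(x)>3\delta$ on $E_{Q_j}$. Integrate this inequality with respect to $\nu$. The triples in which $y$ or $z$ lies outside $\bigcup Q_j^\circ$ contribute at most
$$2\int c_\mu^2\,d(\mu-\nu)=O(\delta^2\|\mu\|).$$
The triples with $y,z$ in the same inner square contribute $O(\delta^2\|\mu\|)$, by Lemma 2.1 and (4.6). Hence
$$\int_{\mathcal T}c^2\,d\nu^3=(3\delta+O(\delta^2))\|\mu\|.\tag{4.8}$$

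By Lemma 2.1, replacing each point by the center of its square changes the function $c$ by $O(\delta^2\|\mu\|^{1/2})$ in $L^2(\mathcal T,\nu^3)$. So (4.8) and (4.7) give the two assertions of (iv). ∎

*Proof of Theorem A.* Let $\omega_+$ and $\omega_-$ be the supremum and infimum of $\gamma(E)/\mathfrak c(E)$ over all $\varepsilon$-dilute sets with $\mathfrak c(E)>0$. By (T), both lie between two positive absolute constants. Fix such a set $E$, and take the family of Lemma 4.4.

Suppose that $t\asymp1$ and that $F_j\subset Q_j^\circ$ are compact sets with $\gamma(F_j)=(1+O(\delta^2))tm_j$. After filling, these sets satisfy (1.2) with $r_j=\ell_j$. By Lemma 4.4(ii) and (iv), Theorem B applies with a constant multiple of $\delta$ in place of $\delta$. It gives
$$\gamma\Big(\bigcup_jF_j\Big)=\Big(t-\frac\delta2t^3+O(\delta^{9/8})\Big)\mathfrak c(E).\tag{4.9}$$

Each $E_{Q_j}$ is $\varepsilon$-dilute. By Lemmas 4.3(ii) and 4.4(i),
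$$\gamma(E_{Q_j})\le\omega_+\mathfrak c(E_{Q_j})\le tm_j,\qquad t=\omega_+(1+\delta/2+C\delta^2).$$
Moreover $tm_j\le\gamma(Q_j^\circ)$, since $m_j\lesssim\varepsilon\ell_j$. By the observation in Section 2.1, we can enlarge $E_{Q_j}$ to a set $F_j\subset Q_j^\circ$ of capacity $(1+O(\delta^2))tm_j$. Then (4.9) and Lemma 4.4(iii) yield
$$\frac{\gamma(E)}{\mathfrak c(E)}\le\omega_++\frac\delta2(\omega_+-\omega_+^3)+C\delta^{9/8}.$$
Taking the supremum over $E$ gives $\omega_+^3-\omega_+\lesssim\delta^{1/8}$. Hence $\omega_+\le1+C\delta^{1/8}$.

For the lower bound, Lemma 4.3(ii) gives $\gamma(E_{Q_j})\ge tm_j$ with $t=\omega_-(1+\delta/2)$. This time choose $F_j\subset E_{Q_j}$ of capacity $(1+O(\delta^2))tm_j$. By (4.9) and monotonicity,
$$\frac{\gamma(E)}{\mathfrak c(E)}\ge\omega_-+\frac\delta2(\omega_--\omega_-^3)-C\delta^{9/8}.$$
Taking the infimum gives $\omega_--\omega_-^3\lesssim\delta^{1/8}$. Since $\omega_-$ is bounded away from zero, $\omega_-\ge1-C\delta^{1/8}$. The theorem follows with $\alpha=1/(8A)$. ∎

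## 5. Self-similar Cantor sets

In this section the implied constants may depend on the similarities. For a word $I=(i_1,\dots,i_k)$ write $f_I=f_{i_1}\circ\dots\circ f_{i_k}$. Fix $x_0\in K$, and put
$$\nu_k=N^{-k}\sum_{|I|=k}\delta_{f_I(x_0)}.$$

The set $K$ is Ahlfors regular of dimension one, and it is purely unrectifiable [19, Section 5.4]. Hence $\gamma(K)=0$ by [8].

**Lemma 5.1.** *We have $0<\Lambda<\infty$ and $c^2(\nu_k)=\Lambda k+O(\sqrt k)$. Moreover, $c^2_{\nu_k}\lesssim k$ on the support of $\nu_k$.*

*Proof.* The pieces $f_i(K)$ are at positive distance from one another, so $\Lambda<\infty$ by (2.1).

Consider the triples whose smallest common piece $f_I(K)$ has $|I|=g$. By scaling, they contribute $N^g\cdot N^{-3g}\cdot N^{2g}\Lambda=\Lambda$ to $c^2(\nu)$. If $\Lambda$ were zero, then $c^2(\nu)=0$, and $K$ would lie in a line. This contradicts pure unrectifiability.

The triples not contained in a single piece of generation $k$ thus contribute exactly $\Lambda k$. Lemma 2.1 applies to these pieces with $s\asymp1$ and $\theta\lesssim1$. It gives $c^2(\nu_k)=\Lambda k+O(\sqrt k)$.

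Finally, (2.1) shows that each of the $k$ generations contributes $O(1)$ to $c^2_{\nu_k}$. ∎

*Proof of Theorem C.* (i) Write $\gamma_n=\gamma(K_n)$, so that $\gamma_n>0$. The sets $K_n$ converge to $K$ in the Hausdorff metric, and $K$ has connected complement. The filled sets $K_n$ therefore lie in arbitrarily small neighborhoods of $K$ for large $n$. In particular $\gamma_n\to0$.

Fix a small $\delta>0$, and let $1\le k\le\delta\gamma_n^{-2}$. We have
$$K_{n+k}=\bigcup_{|I|=k}f_I(K_n).$$
For large $n$, the filled pieces satisfy (1.2) with centers $f_I(x_0)$, radii $r_I\asymp N^{-k}$, and a fixed $s$. Here $\rho=\gamma_n\nu_k$ and $S=\gamma_n$. Grouping the pieces by their smallest common ancestor with a given piece, we find
$$D_I\lesssim\gamma_n\sum_{l\ge0}N^{-l}\lesssim\gamma_n.$$
Lemma 5.1 gives $c_\rho^2\lesssim k\gamma_n^2\le\delta$. So for all $n\ge n_0(\delta)$, Theorem B applies with a constant multiple of $\delta$, and
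$$\gamma_{n+k}=\gamma_n\Big(1-\frac\Lambda6k\gamma_n^2+O(\delta^{9/8})\Big).$$
Equivalently,
$$\gamma_{n+k}^{-2}=\gamma_n^{-2}+\frac\Lambda3k+O(\delta^{9/8}\gamma_n^{-2}).\tag{5.1}$$

Define $n_{i+1}=n_i+\lfloor\delta\gamma_{n_i}^{-2}\rfloor$, with $n_0$ large. By (5.1),
$$\gamma_{n_{i+1}}^{-2}-\gamma_{n_i}^{-2}=\big(\Lambda/3+O(\delta^{1/8})\big)(n_{i+1}-n_i).$$
Sum over $i$, and use (5.1) again for the indices between $n_i$ and $n_{i+1}$. It follows that every limit point of $\gamma_n^{-2}/n$ equals $\Lambda/3+O(\delta^{1/8})$. Letting $\delta\downarrow0$ proves (i).

(ii) Write $\gamma=\gamma(K(\lambda))$. By [7], $\gamma^2\asymp4\lambda-1$ as $\lambda\downarrow1/4$. Fix a small $\delta$, and put $k=\lfloor\delta/(4\lambda-1)\rfloor$. Split $K(\lambda)$ into its $4^k$ pieces of generation $k$, each of capacity $\lambda^k\gamma$. For $\lambda$ close to $1/4$,
$$S=(4\lambda)^k\gamma=(1+\delta+O(\delta^2))\gamma .$$

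Define $\Lambda(\lambda)$ and $\nu_k$ as before, using the natural measure of $K(\lambda)$. Dominated convergence on the space of words gives $\Lambda(\lambda)\to\Lambda$. Generation $g$ now contributes $(4\lambda)^{-2g}\Lambda(\lambda)$ to the curvature. The proof of Lemma 5.1 therefore gives, for $\lambda$ close enough to $1/4$,
$$c^2(\nu_k)=(1+O(\delta))\Lambda k,\qquad c_{\nu_k}^2\lesssim k.$$

As in (i), we have $D_I\lesssim\gamma$, and $\rho=S\nu_k$ satisfies $c_\rho^2\lesssim\delta$. Theorem B gives
$$S-\gamma=\frac\Lambda6k\gamma^3+O(\delta^{9/8}\gamma).$$
Dividing by $\delta\gamma$, we obtain
$$\frac{\Lambda\gamma^2}{6(4\lambda-1)}=1+O(\delta^{1/8})$$
for all $\lambda$ sufficiently close to $1/4$. Letting $\delta\downarrow0$ completes the proof. ∎

## References

[1] L. V. Ahlfors, Bounded analytic functions, *Duke Math. J.* 14 (1947), 1–11.

[2] G. David and S. Semmes, *Singular integrals and rectifiable sets in $\mathbb R^n$*, Astérisque 193 (1991).

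[3] V. Ya. Eiderman, Hausdorff measure and capacity associated with Cauchy potentials, *Math. Notes* 63 (1998), 813–822.

[4] P. R. Garabedian, Schwarz's lemma and the Szegő kernel function, *Trans. Amer. Math. Soc.* 67 (1949), 1–35.

[5] J. Garnett, Positive length but zero analytic capacity, *Proc. Amer. Math. Soc.* 24 (1970), 696–699.

[6] K. Jia, L. Mangiapanello, C. Marshall and V. Risner, Nearly sharp uniform projection bounds and superlinear Vitushkin inequalities for deterministic self-similar sets, arXiv:2610.22908.

[7] J. Mateu, X. Tolsa and J. Verdera, The planar Cantor sets of zero analytic capacity and the local $T(b)$-theorem, *J. Amer. Math. Soc.* 16 (2003), 19–28.

[8] P. Mattila, M. S. Melnikov and J. Verdera, The Cauchy integral, analytic capacity, and uniform rectifiability, *Ann. of Math.* 144 (1996), 127–136.

[9] M. S. Melnikov, Analytic capacity: discrete approach and curvature of measure, *Sb. Math.* 186 (1995), 827–846.

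[10] M. S. Melnikov and J. Verdera, A geometric proof of the $L^2$ boundedness of the Cauchy integral on Lipschitz graphs, *Internat. Math. Res. Notices* (1995), 325–331.

[11] F. Nazarov, S. Treil and A. Volberg, The $Tb$-theorem on non-homogeneous spaces, *Acta Math.* 190 (2003), 151–239.

[12] A. D. Sarkar, Subadditivity of analytic capacity, arXiv:2612.12389.

[13] X. Tolsa, On the analytic capacity $\gamma_+$, *Indiana Univ. Math. J.* 51 (2002), 317–343.

[14] X. Tolsa, Painlevé's problem and the semiadditivity of analytic capacity, *Acta Math.* 190 (2003), 105–149.

[15] X. Tolsa, *Analytic capacity, the Cauchy transform, and non-homogeneous Calderón–Zygmund theory*, Birkhäuser, 2014.

[16] J. Verdera, On the $T(1)$-theorem for the Cauchy integral, *Ark. Mat.* 38 (2000), 183–199.

[17] M. Younsi and T. Ransford, Computation of analytic capacity and applications to the subadditivity problem, *Comput. Methods Funct. Theory* 13 (2013), 337–382.

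[18] D. Zhong, Smith's slope problem and finite variations of analytic capacity, arXiv:2611.38513.

[19] J. E. Hutchinson, Fractals and self-similarity, *Indiana Univ. Math. J.* 30 (1981), 713–747.
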